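\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Cliff}{\mathrm{Cliff}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Supersingular curves in a fixed characteristic]{Supersingular curves of arbitrary genus\\ in a fixed characteristic}
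\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the dimension of the intersection of the Torelli locus $\cJ_g$ with the supersingular locus $\cS_g$ when the characteristic $p$ is fixed and the genus is arbitrary. We prove that smooth supersingular curves of genus $g$ have fewer than $\frac45g+\frac{34(g-1)}{p-1}+8$ moduli. For every prime $p>720$ and every $g$, we deduce that $\lfloor 3g/4\rfloor\le\dim(\cS_g\cap\cJ_g)\le\frac{59}{60}g$. The proof studies the Kodaira-Spencer map through the singularities of curves that are invariant under derivations, and through vector bundles of rank two.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime number $p$, put $k=\overline{\mathbb F}_p$, and let $g\ge2$. All moduli spaces are taken over $k$. We write $\cM_g\subset\cM_g^{ct}$ for the moduli spaces of smooth curves and of stable curves of compact type, and $\cJ_g\subset\cA_g$ for the image of $\cM_g^{ct}$ in the moduli space of principally polarized abelian varieties.

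An abelian variety is \textit{supersingular} if it is geometrically isogenous to a power of a supersingular elliptic curve, and a curve is supersingular if its Jacobian is. These conditions define closed loci $\cS_g\subset\cA_g$ and $\cM_g^{ss}\subset\cM_g$. Li and Oort \cite{lioort} proved that $\dim\cS_g=\lfloor g^2/4\rfloor$. In \cite{oort}, Remark 6.3, Oort asked for the dimension of
$$\cS_g\cap\cJ_g,$$
and observed that products of Jacobians of small genus make it grow at least linearly with $g$.

For $g\le3$ we have $\cJ_g=\cA_g$, so the first case of interest is $g=4$. There, every component has dimension at least three; see \cite{pries}, Theorem 1.1 and its proof. Harashita \cite{harashita} obtained equality for the components through a non-hyperelliptic superspecial curve, and Dragutinovi\'c \cite{drag} showed that $\cS_4\cap\cJ_4$ is pure of dimension three when $p=2$.

For general $g$, the upper bounds that we know in the literature come from the $p$-rank zero locus. It has dimension $2g-3$ by Faber and van der Geer \cite{fvdg}, and for $g\ge3$ none of its components is supersingular by Achter and Pries \cite{ap}. Thus $\dim\cM_g^{ss}\le2g-4$ for $g\ge3$. Recently, Urbanik and Yang \cite{uy} proved that, for a fixed $g\ge16$, the positive-dimensional components of $\cS_g\cap\cJ_g$ for all $p$ together are not Zariski dense in the Torelli locus over $\mathbb Z$. That result concerns primes which are large in terms of $g$.

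Here we fix $p$ and allow every genus. In Theorem \ref{thm:main}, we prove that
\begin{equation}\label{eq:main}
\dim\cM_g^{ss}<\frac45\,g+\frac{34(g-1)}{p-1}+8 .
\end{equation}
The coefficient of $g$ is smaller than $2$ for $p\ge31$ and smaller than $1$ for $p\ge173$. In Corollary \ref{cor:torelli}, we conclude that
\begin{equation}\label{eq:torelli}
\left\lfloor\frac{3g}4\right\rfloor\le\dim(\cS_g\cap\cJ_g)\le\frac{59}{60}\,g\qquad\text{for all }p>720\text{ and all }g\ge2.
\end{equation}
In particular, the inequality $\dim(\cS_g\cap\cJ_g)\le g-1$, which for $(g,p)=(4,2)$ is the main theorem of \cite{drag}, holds in all genera at once for these primes, with a saving that is linear in $g$. We do not determine the exact dimension in general, and we obtain nothing new for $p\le29$; see Remark \ref{rem:open}.

The proof starts from the quotients of a supersingular Jacobian, which supply many differentials on which the Kodaira-Spencer map has small rank (Section \ref{sec:def}). A large family could still move in directions supported on the common zeros of these differentials. In Section \ref{sec:base}, we limit such directions by showing that they produce deep cusps on a projective model of the curve. In Sections \ref{sec:series} and \ref{sec:dim}, we attach a bundle of rank two to three differentials. For a large family these bundles are very unstable, and their quotients give a linear series that Castelnuovo's bound forbids.

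Several tools are borrowed from complex geometry. The map in Lemma \ref{lem:U}(2) is a form of the adjoint construction of Collino and Pirola \cite{cp}. Its use for double covers follows the argument for hyperelliptic curves in \cite{np}. Relating the Clifford index to divisors that support a deformation is the method of \cite{bgn}.

\section{Deformations of supersingular curves}\label{sec:def}

In Sections \ref{sec:def}--\ref{sec:series}, we assume $p\ge5$. Let $Z$ be a reduced irreducible component of the supersingular locus in an \'etale chart of $\cM_g$, and put $d=\dim Z$. Let $K$ be a separable closure of $k(Z)$, let $C/K$ be the generic curve, and let $J$ be its Jacobian. We write
$$\Omega=\Omega^1_{C/K},\qquad V=H^0(C,\Omega)\subset H=H^1_{dR}(C/K),$$
and $\nabla$ for the Gauss-Manin connection on $H$.

As $Z\to\cM_g$ is unramified, the Kodaira-Spencer map identifies $T=\mathrm{Der}_k(K)$ with a $d$-dimensional subspace of $H^1(C,\Omega^{-1})$. Let $N\subset H^0(C,\Omega^2)$ be its annihilator. We keep the same letters after extending scalars to $\Kbar$.

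A \textit{lift} of $\partial\in T$ is a derivation $X$ of $K(C)$ extending $\partial$. It acts on rational differentials by
$$\Lie_X(u\,\dd v)=X(u)\,\dd v+u\,\dd X(v).$$
For a closed point $P$, we write $X_P$ for a lift of the same $\partial$ that preserves $\cO_P$. The polar part of $X$ at $P$ is, by definition, that of the rational vector field $X-X_P$. Up to sign, these polar parts represent the class of $\partial$ in $H^1(C,\Omega^{-1})$. Hence, for an effective divisor $B$, the space
$$T_B=\ker\big(T\to H^1(C,\Omega^{-1}(B))\big)$$
consists of the derivations having a lift with poles bounded by $B$.

\begin{lem}\label{lem:gm}
Let $\eta_j\in V$, and let $X_j$ be lifts of $\partial_j\in T$. Suppose that $u\in K(C)$ satisfies $u-\sum_j\eta_j(X_j-X_{j,P})\in\cO_P$ for all $P$. Then $\sum_j\Lie_{X_j}\eta_j-\dd u$ is a regular differential, equal in $H$ to $\sum_j\nabla_{\partial_j}\eta_j$.
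\end{lem}

\begin{proof}
Take regular lifts $X_{j,\alpha}$ on an affine cover. By \cite{ko}, the class $\sum_j\nabla_{\partial_j}\eta_j$ is given by the cocycle
$$\Big(\sum_j\Lie_{X_{j,\alpha}}\eta_j,\ \sum_j\eta_j(X_{j,\alpha}-X_{j,\beta})\Big).$$
Subtract the coboundary of the regular functions $u-\sum_j\eta_j(X_j-X_{j,\alpha})$, and use that $\Lie_v\eta=\dd(\eta(v))$ for a vector field $v$.
\end{proof}

By a \textit{quotient} of $J$ we always mean a quotient by an abelian subvariety. All abelian subvarieties of $J_{\Kbar}$ are defined over $K$ by Chow's theorem; see \cite{conrad}, Section 3. Since $J$ is supersingular, each quotient has further quotients of every smaller dimension. A quotient $A$ of dimension $i$ gives an $i$-dimensional subspace $V_A\subset V$ and a $\nabla$-stable subspace $H_A\subset H$. The map $H^1(A,\cO)\to H^1(J,\cO)$ is injective, so $H_A\cap V=V_A$.

For a cover $\pi:C\to C_0$, the homomorphism $\pi^*:\mathrm{Jac}(C_0)\to J$ induces the trace map on differentials. Thus the elements of $V_A$ have trace zero whenever $A$ is a quotient of $J/\pi^*\mathrm{Jac}(C_0)$.

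For a rational differential $\psi$ on $C_{\Kbar}$, let $c(\psi)$ be the codimension of
$$\{\eta\in V:\psi\eta\in N\}\quad\text{in}\quad\{\eta\in V:\psi\eta\text{ is regular}\}.$$
If $\psi$ is regular, this is the rank of the cup product map $T\to H^1(C,\cO)$, $\xi\mapsto\xi\psi$. For linearly independent $\omega_1,\omega_2\in V$ with divisor of common zeros $B$, we put
$$c(\omega_1,\omega_2)=c(\omega_1)+c(\omega_2)+\dim T_B.$$

\begin{lem}\label{lem:quot}
If $A$ is a quotient of $J$ of dimension $i\ge1$, then $c(\psi)\le i-1$ for all $\psi\in V_A$. If $i=1$, then $V_A$ is $\nabla$-stable.
\end{lem}

\begin{proof}
Choose an elliptic curve $E\subset A$. It is supersingular, so it descends to $k$ and its Kodaira-Spencer map vanishes. By functoriality, $T\cdot V_A$ lies in the kernel of the surjection $H^1(A,\cO)\to H^1(E,\cO)$, which has dimension $i-1$.
\end{proof}

\section{Base points in characteristic $p$}\label{sec:base}

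The goal of this section is to find, when $d$ is large, a pair of differentials with $c(\omega_1,\omega_2)$ small.

Fix an abelian subvariety $J_0\subset J$ with $\dim J_0<(g-1)/2$, and a quotient $A$ of $J/J_0$ of dimension $i\ge2$. Put
$$W=V_A+\sum_EV_E,$$
where $E$ runs over the one-dimensional quotients of $J/J_0$. By Lemma \ref{lem:quot}, we have $c(\psi)\le i-1$ for $\psi\in W$, and $W$ is the intersection of $V$ with the $\nabla$-stable space $H_A+\sum_EV_E$. Let $B$ be the base divisor of $W$.

Choose one of the curves $E$ and write it as $E_0\otimes_kK$. An Abel-Jacobi map gives $f:C\to E$. Let $\omega_1\in W$ be the pullback of a non-zero invariant differential of $E_0$. Then $\omega_1\ne0$, so $f$ is separable, and $c(\omega_1)=0$. Choose $\omega_2\in W$ such that the divisor of common zeros of $\omega_1$ and $\omega_2$ is $B$. We write
$$\Gamma=\mathrm{div}(\omega_1),\qquad\Phi=\omega_1^{-1}W\subset K(C),$$
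and $\vartheta$ for the rational vector field with $\omega_1(\vartheta)=1$.

Each $\partial\in T$ has a unique lift $\partial^f$ that vanishes on $k(E_0)$. It commutes with $\vartheta$, because this is so on $K(E)$. Hence
$$\fL=\{\partial^f+\lambda\vartheta:\partial\in T,\ \lambda\in K\}$$
is a space of dimension $d+1$ that is closed under brackets. Every $X\in\fL$ commutes with $\vartheta$ and satisfies $\Lie_X\omega_1=0$. At a closed point $P$, we have
$$X=X_P+a_P(X)\,\vartheta\quad\text{with}\quad a_P(X)\in\cO_P,$$
since $X-X_P$ maps $\cO_{E,f(P)}$ into $\cO_P$. The function $a_P(X)$ is well defined modulo $\cO_P(-\Gamma)$.

Let $\fF\subset\fL$ consist of the elements with poles bounded by $B$. Equivalently, $X\in\fF$ if $a_P(X)\Phi\subset\cO_P$ for all $P$. We have $H^0(\Omega^{-1}(\Gamma))=K\vartheta$ and $\vartheta\notin\fF$, so $\fF\cong T_B$.

Finally, let $U$ be the space of all $u\in K(C)$ for which there are finitely many $X_j\in\fL$ and $\phi_j\in\Phi$ with
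\begin{equation}\label{eq:U}
u\equiv\sum_ja_P(X_j)\,\phi_j\pmod{\cO_P}\qquad\text{for all }P.
\end{equation}
Then $1\in\Phi\subset U\subset H^0(\cO(\Gamma))$. We put $r=\dim U-1$, so that $i-1\le r\le g-1$.

\begin{lem}\label{lem:U}
The following hold.
\begin{enumerate}
\item Every $Y\in\fF$ preserves $U$.
\item $d\le i-2+r+\dim T_B$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If \eqref{eq:U} holds, then Lemma \ref{lem:gm}, applied to $\eta_j=\phi_j\omega_1$, gives
\begin{equation}\label{eq:du}
\vartheta(u)-\sum_jX_j(\phi_j)\in\Phi .
\end{equation}
Taking $u=0$, we see that $Y(\Phi)\subset\Phi$.

Fix $P$, and put $a_j=a_P(X_j)$ and $b=a_P(Y)$. Expanding $[Y-b\vartheta,X_j-a_j\vartheta]$ shows that we may take
$$a_P([Y,X_j])=Y_P(a_j)-X_{j,P}(b).$$
Since $b\Phi\subset\cO_P$, the function $X_{j,P}(b\phi_j)$ is regular at $P$. Using \eqref{eq:du}, we compute modulo $\cO_P$:
\begin{align*}
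Y(u)=Y_P(u)+b\,\vartheta(u)&\equiv\sum_j\big(Y_P(a_j\phi_j)+b\,X_{j,P}(\phi_j)+a_jb\,\vartheta(\phi_j)\big)\\
&\equiv\sum_j\big(a_P([Y,X_j])\,\phi_j+a_P(X_j)\,Y(\phi_j)\big).
\end{align*}
Thus $Y(u)\in U$.

(2) The elements $X\in\fL$ whose class in $T$ has zero cup product with $\omega_2$ form a space of dimension at least $d+1-(i-1)$. For such an $X$, the polar parts of the functions $a_P(X)\,\omega_2/\omega_1$ are those of a global function, which lies in $U$. This defines a linear map to $U/K$ with kernel $\fF$.
\end{proof}

We will use Castelnuovo's bound in the following form.

\begin{prop}\label{prop:cast}
An integral non-degenerate curve of degree $n$ in $\PP^s$, $s\ge2$, over an algebraically closed field has arithmetic genus at most
$$\sum_{j\ge1}\max\{0,\ n-1-j(s-1)\}\le\frac{n^2}{2(s-1)}.$$
\end{prop}

\begin{proof}
For positive characteristic, see \cite{rathmann}, Section 2, and \cite{ballico}.
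\end{proof}

For $P\in C(K)$, let $\delta_P\ge0$ be the largest pole order at $P$ of an element of $\fF$, and put $\delta=\sum_{P\in C(K)}\delta_P$. The points that are not rational contribute little to $T_B$.

\begin{lem}\label{lem:insep}
We have $\dim T_B\le\delta+4(g-1)/p$.
\end{lem}

\begin{proof}
An element of $\fF$ is determined by its polar parts, and those at rational points span a space of dimension at most $\delta$.

Let $P$ be a point of degree $q>1$ that has multiplicity $\mu\ge1$ in $\Gamma$. Since $K$ is separably closed, $q$ is a power of $p$. If $t$ is an \'etale coordinate at $P$, then $\varpi=t^q-\beta$ is a uniformizer for some $\beta\in K$. Write $\omega_1=w\,\dd t$. For $X\in\fF$, choose $X_P$ with $X_P(t)=0$. The polar part of $X$ is determined by the class of $a_P(X)$ in $\cO_P/(w)=K[t]/(\varpi^\mu)$. The equation $\Lie_X\omega_1=0$ says that
$$\frac{\dd\,a_P(X)}{\dd t}=-X_P(w)\in K\cdot\frac w\varpi+w\,\cO_P .$$
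The kernel of $\dd/\dd t$ on $K[t]/(\varpi^\mu)$ has dimension $\mu q/p$. Therefore the polar parts at $P$ span a space of dimension at most $\mu q/p+1\le2\mu q/p$. Now sum over $P$ and use $\deg\Gamma=2g-2$.
\end{proof}

The size of $p$ enters through the next lemma. The factor $(p-1)/2$ in its proof is the one familiar from Tate's theorem on genus change \cite{tate}.

\begin{lem}\label{lem:cusps}
If $rp>2g-2$, then $(p-1)\,r\,\delta\le12(g-1)^2$.
\end{lem}

\begin{proof}
Let $U^3$ be the span of the products of three elements of $U$, and put
$$U'=U^3+\vartheta(U)\subset H^0(\cO(3\Gamma)).$$
By Lemma \ref{lem:U}, $\fF$ preserves $U$ and $U'$. Let $\pi:C\to C'$ correspond to the subfield generated by $U'$, and let $n=\deg\pi$.

We first show that $n=1$. The elements of $U$ are functions on $C'$ with poles bounded by a divisor of degree at most $(2g-2)/n$. So $rn\le2g-2$, and hence $n<p$. In particular $\pi$ is separable, and $\vartheta(u)\ne0$ for some $u\in U$. Then $\omega_1=\dd u/\vartheta(u)$ is a pullback from $C'$, and so is every element of $W$. The trace is therefore injective on $W$. If $n>1$, then $C'$ has genus at most $(g+1)/2$, so $J_0+\pi^*\mathrm{Jac}(C')\ne J$. A one-dimensional quotient of $J/(J_0+\pi^*\mathrm{Jac}(C'))$ then gives a non-zero element of $W$ with trace zero, a contradiction.

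If $U'\neq U^3$, let $\Lambda=U'$; in this case $\dim\Lambda>\dim U^3\ge3r+1$. If $U'=U^3$, let $\Lambda=U$; in this case $U$ generates $K(C)$, so $r\ge2$. Either way, $\Lambda$ maps $C$ birationally onto a projective curve $C_\Lambda$. Its degree is at most $6(g-1)$ in the first case and $2(g-1)$ in the second. In both cases, Proposition \ref{prop:cast} gives
$$p_a(C_\Lambda)\le6(g-1)^2/r.$$

Let $P\in C(K)$ have $\delta_P\ge1$, and let $Y\in\fF$ have a pole of order $\delta_P$ at $P$. The local ring $R\subset\cO_P$ of $C_\Lambda$ at the image of $P$ is a localization of $K[u_0^{-1}\Lambda]$ for some $u_0\in\Lambda$. Since $Y(\Lambda)\subset\Lambda$, we have $Y(R)\subset R$. If $v\in R$ has order $m$ at $P$ and $p\nmid m$, then $Y(v)$ has order $m-(\delta_P+1)$. By induction, the orders of the elements of $R$ lie in the semigroup generated by $p$ and $\delta_P+1$. This semigroup omits at least $(p-1)\delta_P/2$ positive integers. Adding these contributions over the branches $P$, we get $p_a(C_\Lambda)\ge(p-1)\delta/2$.
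\end{proof}

These lemmas have two consequences. The first will take care of small genera.

\begin{cor}\label{cor:small}
If $p>12g$, then $d\le g-1$.
\end{cor}

\begin{proof}
Take $J_0=0$ and $i=2$. Lemmas \ref{lem:U} and \ref{lem:insep} give $d\le r+\delta$, which suffices if $\delta=0$. Otherwise, Lemma \ref{lem:cusps} gives $r\delta\le(g-1)^2/g<g-1$, and so $r+\delta\le r\delta+1\le g-1$.
\end{proof}

From now on, we write
$$\epsilon=\frac{34(g-1)}{p-1}.$$

\begin{prop}\label{prop:pair}
Assume that $p\ge31$ and $d\ge\frac45(g-1)+\epsilon$. For every abelian subvariety $J_0\subset J$ of dimension less than $(g-1)/2$, there are linearly independent $\omega_1,\omega_2\in V_{J/J_0}$ with $c(\omega_1,\omega_2)\le\epsilon+1$.
\end{prop}

\begin{proof}
Put $\lambda=15(g-1)/(p-1)$, so that $2\lambda+4(g-1)/p<\epsilon$. We apply the construction above with $i=\lceil\lambda\rceil+1$, which is possible because $2\le i\le\lceil g/2\rceil+1\le\dim J/J_0$. Then $r\ge\lambda$, and Lemma \ref{lem:cusps} gives $r\delta\le\frac45(g-1)\lambda$.

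If $\delta\ge\lambda$, then $(r-\lambda)(\delta-\lambda)\ge0$ yields $r+\delta\le\lambda+\frac45(g-1)$. Lemmas \ref{lem:U} and \ref{lem:insep} then give $d<\frac45(g-1)+\epsilon$, against the assumption. Hence $\delta<\lambda$, and
$$c(\omega_1,\omega_2)\le(i-1)+\delta+4(g-1)/p\le\epsilon+1.\qedhere$$
\end{proof}

\section{Linear series and bundles of rank two}\label{sec:series}

In this section, we work over $\Kbar$. The Clifford index of a line bundle $D$ on $C$ is
$$\Cliff(D)=\deg D-2h^0(D)+2=g+1-h^0(D)-h^1(D).$$
It is the same for $D$ and $\Omega\otimes D^{-1}$. We call a morphism $\pi:C\to C_0$ of degree $n$, onto a smooth curve of genus $h$, a \textit{small cover} if
$$n\in\{3,4\}\quad\text{and}\quad nh<(5-n)g/10.$$

\begin{lem}\label{lem:cliff}
Assume that $C$ is not a double cover of a curve. Let $D$ be a line bundle with
$$\deg D\le g-1,\qquad h^0(D)\ge\frac g{10}+2,\qquad\Cliff(D)<\frac{3g}{10}-1.$$
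Then the moving part of $|D|$ is the pullback, under a small cover, of a complete non-special linear series.
\end{lem}

\begin{proof}
Removing base points preserves the hypotheses, so assume there are none. Put $s=h^0(D)-1$. Let $C_0$ be the normalization of the image of $C$ in $\PP^s$, let $h$ be its genus, and let $n$ be the degree of $\pi:C\to C_0$.

Suppose $n=1$. Put $\rho=s-1\ge g/10$ and $\gamma=\Cliff(D)+1$. Then $0<\gamma<3g/10\le3\rho$ and $\gamma+2\rho=\deg D-1<g$. Proposition \ref{prop:cast} gives
$$g\le\sum_{j\ge1}\max\{0,\gamma+(2-j)\rho\}=\max\{2\gamma+\rho,\ 3\gamma,\ 4\gamma-2\rho\}.$$
However, $2\gamma+\rho=\frac32\gamma+\frac12(\gamma+2\rho)<g$, and the other two numbers are also less than $g$.

Hence $n\ge3$. Write $D=\pi^*D_0$, where $h^0(D_0)=s+1$. If $D_0$ were special, Clifford's theorem would give $\Cliff(D)\ge4s$, which is too large. So $\deg D_0=s+h$, and
$$(n-2)s+nh=\Cliff(D)<3g/10.$$
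As $s>g/10$, this forces $n\le4$ and $nh<(5-n)g/10$.
\end{proof}

Let $\omega_1,\omega_2\in V$ be linearly independent, with divisor of common zeros $B$, and let $\psi$ be a rational differential. Let $F$ be the smallest effective divisor for which $\psi$ is a section of $L=\Omega(F-B)$. Then $\omega_1,\omega_2,\psi$ generate $L$, and they define a bundle $M$ of rank two by
$$0\to L^{-1}\to\cO^3\to M\to0.$$

\begin{lem}\label{lem:M}
We have $h^0(M)\ge d+2+h^0(\cO(F))-c(\omega_1,\omega_2)-c(\psi)$.
\end{lem}

\begin{proof}
Since $\deg B<2g-2$, the space $N_B=N\cap H^0(\Omega^2(-B))$ has dimension
$$3g-3-\deg B-(d-\dim T_B).$$
Consider the triples $(\eta_1,\eta_2,\eta_3)\in V\times V\times H^0(\Omega(-F))$ for which $\omega_1\eta_1$, $\omega_2\eta_2$ and $\psi\eta_3$ lie in $N$. They form a space of dimension at least
$$2g+h^0(\Omega(-F))-c(\omega_1)-c(\omega_2)-c(\psi).$$
The sum of the three products lies in $N_B$, and a triple with sum zero is a section of $M^\vee\otimes\Omega$. Therefore
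$$h^1(M)\ge d+3-g+\deg B+h^0(\Omega(-F))-c(\omega_1,\omega_2)-c(\psi).$$
Add $\chi(M)=\deg F-\deg B$, and apply Riemann-Roch to $\cO(F)$.
\end{proof}

Let $D$ be a quotient line bundle of $M$ of minimal degree, and let $\nu$ be the degree of the polar divisor of $\psi$. The kernel of $M\to D$ is $L\otimes D^{-1}$, and $h^0(L\otimes D^{-1})\le h^1(D)+\nu$. By Nagata's theorem \cite{nagata}, a $\PP^1$-bundle over $C$ has a section of self-intersection at most $g$, which means that $2\deg D\le\deg M+g$. We obtain
\begin{equation}\label{eq:D}
\Cliff(D)\le g+1+\nu-h^0(M)\qquad\text{and}\qquad\deg D\le\frac{3g-2+\nu}2.
\end{equation}
The surjection $\cO^3\to D$ is given by sections $s_1,s_2,s_3$ of $D$ without common zeros, and
\begin{equation}\label{eq:rel}
s_1\omega_1+s_2\omega_2+s_3\psi=0.
\end{equation}
Note that $s_3=0$ is possible only if $D\cong\Omega(-B)$.

\section{Dimension of the supersingular locus}\label{sec:dim}

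We recall the Castelnuovo-Severi inequality; see \cite{stichtenoth}, Theorem 3.11.3. If $\pi:C\to C_0$ has degree $n$, the curve $C_0$ has genus $h$, and $y$ generates $\Kbar(C)$ over $\Kbar(C_0)$, then
\begin{equation}\label{eq:CS}
g\le nh+(n-1)(\deg y-1).
\end{equation}

\begin{thm}\label{thm:main}
For every prime $p$ and every $g\ge2$, each irreducible component of $\cM_g^{ss}$ has dimension less than
$$\frac45\,g+\frac{34(g-1)}{p-1}+8.$$
\end{thm}

\begin{proof}
For $p\le29$, this number exceeds the dimension $2g-3$ of the $p$-rank zero locus (\cite{fvdg}, Theorem 2.3). So let $p\ge31$, and suppose that
$$d\ge\tfrac45g+\epsilon+8,$$
with $g$ minimal. Call a pair $(\omega_1,\omega_2)$ \textit{good} if $c(\omega_1,\omega_2)\le\epsilon+1$. Good pairs exist by Proposition \ref{prop:pair}. For a good pair and any $\psi$, Lemma \ref{lem:M} reads
\begin{equation}\label{eq:h0M}
h^0(M)\ge\tfrac45g+9+h^0(\cO(F))-c(\psi).
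\end{equation}
For $\psi=0$, we have $F=0$ and $M=\cO\oplus\Omega(-B)$, so $h^0(\Omega(-B))\ge\frac45g+9$. Together with Clifford's theorem, this gives
\begin{equation}\label{eq:deg}
g\ge45\qquad\text{and}\qquad\deg(\omega_2/\omega_1)=\deg\Omega(-B)\ge\tfrac85g+16.
\end{equation}
We will only use differentials $\psi$ with $\nu\le8$. For these, \eqref{eq:D} and \eqref{eq:deg} show that $s_3\ne0$ in \eqref{eq:rel}.

\medskip
\noindent\textit{Step 1: $C_{\Kbar}$ is not a double cover.}
Suppose that $\pi:C\to C_0$ has degree two, with involution $\iota$, and that $C_0$ has genus $h$.

If $h\ge(g-1)/2$, then $2\le h\le(g+1)/2$ and $\pi$ has at most four branch points. The supersingular curve $C_0$ and these points determine $C$ up to finitely many choices. By the minimality of $g$, we get $d<\frac25(g+1)+\epsilon+12$, which is impossible for $g\ge45$.

If $h<(g-1)/2$, Proposition \ref{prop:pair} with $J_0=\pi^*\mathrm{Jac}(C_0)$ gives a good pair of anti-invariant differentials. They define the Koszul sequence
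$$0\to\Omega^{-1}(B)\to\cO^2\to\Omega(-B)\to0.$$
Let $T'=\{\xi\in T:\xi\omega_1=\xi\omega_2=0\}$. The connecting homomorphism identifies $T'/T_B$ with a subspace of $H^0(\Omega(-B))/\langle\omega_1,\omega_2\rangle$. It commutes with $\iota$, since both maps in the sequence anticommute with $\iota$. The automorphism scheme of $C$ is unramified, so $\iota$ is defined over $K$ and fixes every element of $T$. Hence $T'/T_B$ lands in the invariant part, which has dimension at most $h$. This gives $d\le h+\epsilon+1$, a contradiction.

\medskip
\noindent\textit{Step 2: $C_{\Kbar}$ has no small cover.}
Suppose that $\pi:C\to C_0$ is one, with $n$ and $h$ as before. By Step 1, it has no intermediate cover. Proposition \ref{prop:pair} gives a good pair of differentials with trace zero. We now construct a non-zero $\psi$, pulled back from $C_0$, such that
\begin{equation}\label{eq:psi}
c(\psi)=0,\qquad\nu\le8,\qquad h^0(\cO(F))\ge\nu-5.
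\end{equation}

If $h\ge1$, let $A$ be the quotient of $J$ by the image of $n-\pi^*\pi_*$. It has dimension $h$, and the composite $\mathrm{Jac}(C_0)\to A\to\mathrm{Jac}(C_0)$ is multiplication by $n$. So $V_A$ consists of pullbacks from $C_0$. By Lemma \ref{lem:quot}, a one-dimensional quotient of $A$ provides $\psi$, with $\nu=0$.

If $h=0$, then $h^0(\pi^*\cO(2))=3$, since otherwise \eqref{eq:CS} would give $g\le(n-1)(2n-1)\le21$. Thus the scheme $\mathrm{Mor}(C,\PP^1)$ has a three-dimensional tangent space at $\pi$, and the $\mathrm{PGL}_2$-orbit of $\pi$ is open and smooth. As $K$ is separably closed, we may take $\pi$ to be given by a function $x\in K(C)$ with simple poles. Let $\psi=\dd x$. Then $\nu=2n$ and $1,x,x^2\in H^0(\cO(F))$.

To see that $c(\dd x)=0$, take $\partial\in T$ and its lift $X$ with $X(x)=0$. If $\eta\in V$ and $\eta\,\dd x$ is regular, then $\eta$ vanishes twice at each pole of $x$. Up to sign, the pairing of $\partial$ with $\eta\,\dd x$ is $\sum_P\mathrm{Res}_P(X_P(x)\eta)$. It vanishes, because $X_P(x)$ has at most a double pole at a pole of $x$ and is regular otherwise.

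With this $\psi$, the inequalities \eqref{eq:h0M}, \eqref{eq:psi} and \eqref{eq:D} give
\begin{equation}\label{eq:step2}
h^0(M)-\nu\ge\tfrac45g+4\qquad\text{and}\qquad\Cliff(D)\le\tfrac15g-3.
\end{equation}
We distinguish two cases.

Assume first that $\deg D\ge g$. Then $D'=\Omega\otimes D^{-1}$ has degree between $g/2-5$ and $g-2$, so $h^0(D')\ge3g/20\ge g/10+2$. By Lemma \ref{lem:cliff}, the moving part of $|D'|$ comes from a non-special series under a small cover $\pi':C\to C'$. In particular,
$$\deg D'\ge(g(C')+1)\deg\pi'\qquad\text{and}\qquad\deg D'\le3\,\Cliff(D')\le\tfrac35g-9.$$
A general line bundle of degree at least $g(C')+1$ on $C'$ is globally generated. By pulling back, we find a globally generated $L'$ on $C$ with
$$\deg D'+\nu<\deg L'\le\deg D'+\nu+4.$$
By the minimality of $\deg D$, all line subbundles of $M$ and of $M^\vee\otimes\Omega$ have degree at most $\deg D'+\nu$. Hence $H^0(M\otimes L'^{-1})=0$ and $H^1(M\otimes L')=0$. The base-point-free pencil trick now gives
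$$2h^0(M)\le\chi(M\otimes L')\le\nu+2\deg L'.$$
So $h^0(M)-\nu\le\deg D'+8\le\frac35g-1$, which contradicts \eqref{eq:step2}.

Assume next that $\deg D\le g-1$, and put $s=h^0(D)-1$. The morphism given by $|D|$ does not factor through $\pi$. Otherwise, $s_1/s_3$ and $s_2/s_3$ would be functions on $C_0$, and \eqref{eq:rel} would show that the non-zero pullback $\psi$ has trace zero. Thus $|D|$ separates two points of a general fiber of $\pi$, and so does the pencil of sections vanishing at $s-1$ general points. This pencil defines a function $y$ that generates $\Kbar(C)$ over $\Kbar(C_0)$. By \eqref{eq:CS} and the definition of a small cover,
$$\tfrac3{10}g+1<\deg y\le\deg D-(s-1)=\Cliff(D)+s+1.$$
It follows that $s>g/10+3$, and Lemma \ref{lem:cliff} shows that $|D|$ is pulled back under some small cover. The pencil then has $s-1$ whole fibers of that cover in its base locus. Hence $\deg y\le\deg D-3(s-1)<g/5$, a contradiction.

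\medskip
\noindent\textit{Step 3: the remaining curves.}
Fix a good pair, and a chain of quotients $J=A_g\to\dots\to A_0=0$ with $\dim A_i=i$. Put $V_i=V_{A_i}\otimes\Kbar$. Let $F_i\le B$ be the smallest effective divisor with $V_i\subset H^0(\Omega(F_i-B))$.

The integer $i-h^0(\cO(F_i))$ equals $-1$ for $i=0$ and increases by at most one at each step. For $i=g$, it is at least $g-1-\deg B$, which exceeds $3g/5$ by \eqref{eq:deg}. We may therefore fix $i$ with
$$i-h^0(\cO(F_i))=m,\qquad\text{where }m=\lceil g/10\rceil+2.$$

Let $V_i^\circ\subset V_i$ be the dense open cone of the non-zero $\psi$ with $F=F_i$. For $\psi\in V_i^\circ$, Lemma \ref{lem:quot} and \eqref{eq:h0M} give $h^0(M)\ge\frac45g+10-m$. By \eqref{eq:D}, we get
$$\Cliff(D)<\tfrac3{10}g-6.$$
One of $D$ and $\Omega\otimes D^{-1}$ has degree at most $g-1$. By Lemma \ref{lem:cliff} and Steps 1 and 2, it has $h^0<g/10+2$, and hence degree less than $g/2-4$. As $\deg(\Omega\otimes D^{-1})\ge g/2-1$ by \eqref{eq:D}, this bundle is $D$. Dividing \eqref{eq:rel} by $s_3$, we obtain
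\begin{equation}\label{eq:alpha}
\psi=\alpha_1\omega_1+\alpha_2\omega_2,
\end{equation}
where the smallest effective divisor $\Delta_\psi$ that bounds the poles of $\alpha_1$ and $\alpha_2$ satisfies
\begin{equation}\label{eq:Delta}
\deg\Delta_\psi<g/2\qquad\text{and}\qquad h^0(\cO(\Delta_\psi))<m.
\end{equation}

By \eqref{eq:deg}, there is no non-trivial relation $\beta_1\omega_1+\beta_2\omega_2=0$ in which the poles of $\beta_1,\beta_2$ are bounded by a divisor of degree less than $3g/2$. Consequently, $(\alpha_1,\alpha_2)$ is determined by $\psi$ and is homogeneous in $\psi$. It is also additive whenever $\psi$, $\psi'$ and $\psi+\psi'$ all lie in $V_i^\circ$.

Choose a basis of $V_i$ inside $V_i^\circ$. All partial sums of a general linear combination of this basis lie in $V_i^\circ$. So, on a dense open subset, $(\alpha_1,\alpha_2)$ agrees with a linear map $V_i\to\Kbar(C)^2$. We use the same letters for this linear map, which satisfies \eqref{eq:alpha} on all of $V_i$. Let $\Delta$ be the smallest effective divisor that bounds the poles of all its values. Then $\Delta=\Delta_\psi$ for general $\psi$.

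Choose $\lambda\in\Kbar$ such that $\omega_1+\lambda\omega_2$ generates $\Omega(-B)$ at every point of $\Delta$, and consider
$$\alpha_2-\lambda\alpha_1:V_i\to H^0(\cO(\Delta)).$$
If $\psi$ lies in the kernel, then $\psi=\alpha_1\cdot(\omega_1+\lambda\omega_2)$. The function $\alpha_1$ is regular outside $\Delta$, and at the points of $\Delta$ its poles are bounded by $F_i$. So the kernel has dimension at most $h^0(\cO(F_i))$, and $h^0(\cO(\Delta))\ge m$. This contradicts \eqref{eq:Delta} and finishes the proof.
\end{proof}

We now pass from smooth curves to the whole Torelli locus.

\begin{cor}\label{cor:torelli}
For every prime $p>720$ and every $g\ge2$, we have
$$\left\lfloor\frac{3g}4\right\rfloor\le\dim(\cS_g\cap\cJ_g)\le\frac{59}{60}\,g.$$
\end{cor}

\begin{proof}
The Jacobian of a curve of compact type is the product of the Jacobians of its components. The Torelli map on smooth curves and the product maps have finite fibers. So $\dim(\cS_g\cap\cJ_g)$ is the maximum of $\sum_j\dim\cM_{g_j}^{ss}$ over the partitions $g=\sum_jg_j$ for which these loci are non-empty, where a part $g_j=1$ contributes zero.

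For $2\le g_j\le60$, Corollary \ref{cor:small} gives $\dim\cM_{g_j}^{ss}\le g_j-1\le\frac{59}{60}g_j$. For $g_j>60$, we use Theorem \ref{thm:main} and $\frac45+\frac{34}{720}+\frac8{60}<\frac{59}{60}$. This proves the upper bound.

The lower bound is Oort's product construction, with factors of genus four. Write $g=4a+b$ with $0\le b\le3$. Then $\cS_g\cap\cJ_g$ contains the image of $(\cM_4^{ss})^a\times\cS_b$. By \cite{pries}, Theorem 1.1, its dimension is at least $3a+\lfloor b^2/4\rfloor=\lfloor3g/4\rfloor$.
\end{proof}

\begin{rem}\label{rem:open}
The lower bound in Corollary \ref{cor:torelli} is valid for every prime, and the natural guess is that $\dim(\cS_g\cap\cJ_g)=\lfloor3g/4\rfloor$ for all $g$ and $p$. We have not proved this, and our argument falls short of it in two places. First, Lemma \ref{lem:cusps} is too weak for small primes, so the case $p=2$ treated in \cite{drag} does not follow from our results. Second, the coefficient $\frac45=1-(\frac3{10}-\frac1{10})$ is what Castelnuovo's bound yields in Lemma \ref{lem:cliff}, however large $p$ is.
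\end{rem}

\end{document}
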